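\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\tp}{\mathsf T}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
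\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\title[Long-time limits for the defocusing NLS]{Long-time limits of the
defocusing nonlinear Schr\"odinger flow for arbitrary bounded data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the local limits, as time tends to infinity, of solutions of the
defocusing cubic nonlinear Schr\"odinger equation with arbitrary initial data
in $W^{5,\infty}(\R)$. Every limit has one transition energy. Below it, the
limit is reflectionless on the absolutely continuous spectrum of the left half
of the initial datum, and has no spectrum outside the essential spectrum of
that half. Above it, the same is true with the right half. This extends
Remling's theorem from translations to the NLS flow. As the main application,
we determine the local asymptotic states in the Riemann problem between any two
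smooth periodic, finite-gap or small analytic quasi-periodic waves, with large
perturbations and without moment conditions. We also obtain local soliton
resolution on these backgrounds, and for smooth Gross--Pitaevskii data of
finite energy. The proof uses no Riemann--Hilbert problem: the signs needed for
a contour deformation are read off from the subharmonicity of the space-time
transfer matrix.
\end{abstract}
\maketitle

\section{Introduction}

Many solutions of the nonlinear Schr\"odinger equation (NLS) that arise in
applications fill the whole line. Examples are periodic and quasi-periodic wave
trains, their localized perturbations, and fronts between two different trains.
Global existence for such solutions is now known in great generality. Their
behaviour at large times has been found for special backgrounds, by methods that
start from a scattering theory for the background in question. This paper proves
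a long-time theorem in which no background is prescribed.

We work with the defocusing equation
\begin{equation}\label{nls}
 i\partial_tq=-\tfrac12\partial_x^2q+|q|^2q,\qquad
 q(0,\cdot)=q_0\in W^{5,\infty}(\R).
\end{equation}
Throughout, $q$ is the global classical solution constructed by Kotani, Wang, Xu
and Zhang \cite{KWXZ}. Results are stated for $t\to+\infty$. Negative times are
covered by the symmetry $q(t,x)\mapsto\overline{q(-t,x)}$.

\subsection{Limit points of the flow}
For $v\in L^2_\loc(\R)$, consider the self-adjoint Dirac operator
\[
 D_v=i\sigma_3\partial_x+\begin{pmatrix}0&v\\ \bar v&0\end{pmatrix},
 \qquad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
We always write $z=E+iy$. For $y>0$, the solutions of $D_vf=zf$ that are square
integrable at $-\infty$ and at $+\infty$ are, at $x=0$, multiples of
$(1,m_-(z))^\tp$ and $(m_+(z),1)^\tp$, respectively. The Weyl functions $m_\pm$
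map $\C_+$ analytically into the unit disk and have boundary values $m_\pm(E)$
almost everywhere. The potential $v$ is \emph{reflectionless} on $A\subset\R$ if
\[
 m_-(E)=\overline{m_+(E)}\qquad\text{for almost every }E\in A.
\]
This is a rigid property. If $|A|>0$, either half of $v$ determines the other.
The finite-gap potentials are those that are reflectionless on their spectrum
and have finitely many bands. An additional isolated eigenvalue represents a
dark soliton.

From now on $m_\pm$ refer to $q_0$ unless another potential is indicated. Let
$\sigma_\pm$ be the essential spectrum of $D_{q_0}$ on the half-line $\R_\pm$,
and let
\[
 \Sigma_\pm=\{E\in\R:|m_\pm(E)|<1\}
\]
be the essential support of its absolutely continuous spectrum. For sets
$A_\pm\subset\R$ and $e\in[-\infty,\infty]$, put
\[
 A_-\vee_eA_+=\bigl(A_-\cap(-\infty,e)\bigr)\cup\bigl(A_+\cap(e,\infty)\bigr).
\]

\begin{theorem}\label{t1}
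Let $q_0\in W^{5,\infty}(\R)$. Let $t_n\ge0$, $|x_n|+t_n\to\infty$ and
$x_n/t_n\to\xi\in[-\infty,\infty]$. Suppose that $q(t_n,x_n+\cdot)\to q_*$
weakly in $L^2_\loc(\R)$. Then there is $e\in[-\infty,\infty]$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $q_*$ is reflectionless on $\Sigma_-\vee_e\Sigma_+$;
\item $\sigma(D_{q_*})\subset(\sigma_-\vee_e\sigma_+)\cup
 \bigl(\{e\}\cap\sigma(D_{q_0})\bigr)$.
\end{enumerate}
If $\xi$ is finite, so is $e$. If $\xi=\pm\infty$, then $e=\mp\infty$.
\end{theorem}

In particular, every limit point is reflectionless on $\Sigma_-\cap\Sigma_+$,
and it has at most one spectral point outside the essential spectrum of
$D_{q_0}$. For $t_n=0$, part (i) is Remling's theorem for Dirac operators. One
may think of $e$ as the energy of the waves that keep pace with the observer.
Those of lower energy have arrived from the left, and those of higher energy
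from the right.

\subsection{The Riemann problem for non-decaying waves}
The existence of limit points is controlled by the modulus of the reflection
coefficient,
\[
 R(E)=\left|\frac{m_-(E)-\overline{m_+(E)}}{1-m_-(E)m_+(E)}\right|\in[0,1].
\]

\begin{theorem}\label{t2}
If $R\in L^1(\R)$, then $\sup_{\R^2}|q|\le\frac12\int_\R R\,dE$, and the family
$\{q(t,x+\cdot)\}_{(x,t)\in\R^2}$ is precompact for locally uniform convergence.
\end{theorem}

\begin{definition}\label{d3}
A \emph{background} is a function $p\in W^{5,\infty}(\R)$ that is reflectionless
on $\sE=\sigma(D_p)$, where $\sE$ has positive upper Lebesgue density at each of
its points and
\[
 \sum_{k\in\mathbb Z}\bigl|[k,k+1]\setminus\sE\bigr|^{1/2}<\infty.
\]
\end{definition}

Finite-gap potentials are backgrounds. So are all periodic functions in
$W^{5,\infty}$, whose $k$th gap has length $O(|k|^{-5})$. Small analytic
quasi-periodic functions with Diophantine frequencies are backgrounds by the
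spectral results of \cite{FLLZ}.

Let $\cR(\sE)$ be the set of bounded continuous potentials that are
reflectionless on $\sE$ and have spectrum contained in $\sE$. Define
$\cR(\sE,e)$ in the same way, but allow the spectrum to lie in $\sE\cup\{e\}$.
Distances between potentials refer to a fixed metric for locally uniform
convergence.

\begin{theorem}\label{t4}
Let $p_\pm$ be backgrounds with spectra $\sE_\pm$. Suppose that
$q_0\in W^{5,\infty}(\R)$ and $q_0-p_\pm\in W^{2,1}(\R_\pm)$. Then $R\in L^1$,
and for every $\xi\in\R$,
\[
 \dist\Bigl(q(t,x+\cdot),\
 \cR\bigl(\sE_-\vee_{e(\xi)}\sE_+,\,e(\xi)\bigr)\Bigr)\longrightarrow0
 \qquad\text{as }t\to\infty,\ x/t\to\xi.
\]
Here $e(\xi)$ is the unique real number $e$ for which there is a continuous
function $u:\C\setminus\{e\}\to\R$ with the following properties:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u$ vanishes on $\sE_-\vee_e\sE_+$ and is harmonic elsewhere;
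\item $u(z)-|y|(\xi+2E)$ is bounded;
\item each real $E_0\ne e$ has a neighborhood in which $(E_0-e)u>0$ off the
real axis.
\end{enumerate}
\end{theorem}

Thus the spectral set seen along a ray depends only on $\xi$ and $\sE_\pm$. For
example, $p_\pm=0$ gives $u=|y|(\xi+2E)$ and $e(\xi)=-\xi/2$.

\subsection{Further consequences}
When the two spectra agree, the convergence is uniform in $x$.

\begin{corollary}\label{c5}
Let $q_0\in W^{5,\infty}(\R)$, and assume one of the following.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item The hypotheses of Theorem~\ref{t4} hold with $\sE_-=\sE_+=\sE$.
\item $\int_\R\bigl(|q_0'|^2+(|q_0|^2-1)^2\bigr)dx<\infty$, and
$\sE=\R\setminus(-1,1)$.
\end{enumerate}
Let $\{\lambda_j\}$ be the finite or infinite set of eigenvalues of $D_{q_0}$
outside $\sE$. Then
\[
 \lim_{t\to\infty}\ \sup_{x\in\R}\
 \dist\Bigl(q(t,x+\cdot),\ \cR(\sE)\cup\bigcup_j\cR(\sE,\lambda_j)\Bigr)=0.
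\]
\end{corollary}

At large times, therefore, every bounded window contains approximately a wave
isospectral to the background, carrying at most one soliton. In case (B) these
waves are the constants of modulus one and the single dark solitons.

Theorem~\ref{t1} with $x_n=0$ and $q_*=q_0$ gives a necessary condition for
recurrence.

\begin{corollary}\label{c6}
If $q(t_n,\cdot)\to q_0$ weakly in $L^2_\loc$ for some $t_n\to\infty$, then
$q_0$ is reflectionless on $\Sigma_-\cap\Sigma_+$. This applies to every
solution that is almost periodic in time.
\end{corollary}

\begin{remark}
The results identify the isospectral set that is approached. They give neither
a rate nor the position on that set. Where the half-line spectrum is singular,
Theorem~\ref{t1} yields only the inclusion (ii). The focusing equation is not
treated.
\end{remark}

\subsection{Background and comparison}
Global solutions of the cubic NLS with bounded data were constructed in
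\cite{KWXZ} for both signs. That paper also shows that the spectrum and the
spatial growth rates of transfer matrices are conserved. Klaus \cite{Klaus}
proved global well-posedness of the defocusing equation in $M^{\infty,1}$.
Neither work addresses the limit $t\to\infty$.

Much of the interest in that limit comes from Deift's question \cite{Deift} on
almost periodicity in time. Positive answers for NLS are given in
\cite{FLLZ,Zhang}, and counterexamples for KdV and NLS in \cite{CKV,Fail}.
Corollary~\ref{c5} shows that the isospectral sets of the small quasi-periodic
waves in \cite{FLLZ} attract large perturbations, up to solitons.
Corollary~\ref{c6} shows that the reflectionless property, on which the positive
results rest, is necessary on $\Sigma_-\cap\Sigma_+$.

The model for Theorem~\ref{t1} is the theorem of Remling \cite{Rem11}, built on
work of Breimesser and Pearson \cite{BP}: limits of spatial translates are
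reflectionless on the absolutely continuous spectrum. A version for canonical
systems is in \cite{Ach}. The proof uses the fact that spatial transfer matrices
map a disk into itself for all $z\in\C_+$. This fails for transfer matrices in
time. In \cite{Rem15}, Remling proved that reflection coefficients can only
decrease in modulus when a limit is taken, applied this to the Toda and KdV
flows, and examined whether the stronger reflectionless statement can be reached
in a general setting. Kotani \cite{Kot} has also discussed extending Remling's
theorem to the KdV hierarchy. The semicontinuity step in Section~\ref{s:proof}
follows the idea of \cite{Rem15}.

Precise asymptotics for particular backgrounds are obtained by the nonlinear
steepest descent method of Deift and Zhou \cite{DZ}. For defocusing NLS, see
Cuccagna and Jenkins \cite{CJ} for weighted perturbations of a constant
background, and \cite{Jen,FLQ} for steps between plane waves. Perturbed
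finite-gap solutions of the Toda lattice and of KdV are treated in \cite{KT,MT}.
For zero background, Chen \cite{Chen} recently reached arbitrary $L^2$ data. For
steps between periodic waves, the direct and inverse scattering problems were
studied by Zhu \cite{Zhu}. Where the steepest descent results apply, they are
more precise than ours. We know of no earlier long-time result for steps between
general periodic or quasi-periodic waves. The function $u$ in Theorem~\ref{t4}
plays the role of the imaginary part of the $g$-function of \cite{DVZ}.

\subsection{Proof strategy and organization}
Let $P_n=(x_n,t_n)$, and carry the left Weyl solution from the origin to $P_n$.
Its logarithmic size, divided by $|P_n|$, converges along a subsequence to a
harmonic function $u$ on $\C_+$. The logarithmic norm of the transfer matrix,
normalized in the same way, converges to $|u|$. Since the transfer matrix is
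entire, $|u|$ is subharmonic \emph{across the real axis}. Subharmonicity of this
kind is a familiar tool for Lyapunov exponents \cite{CS}. Here it forces $u$ to
have only two nodal domains, which meet the real axis at one point $e$.

To the left of $e$ the transported Weyl solution is exponentially small. A
contour deformation then shows that the limiting spectral measure there does
not change if $m_+$ is replaced by an arbitrary constant. Choosing the constant
so that there is almost no reflection gives (i). Choosing it so that there is no
spectrum gives (ii).

Section~\ref{s:data} collects the spectral identities. Section~\ref{s:phase}
constructs $u$ and $e$. Section~\ref{s:refl} proves Theorem~\ref{t1}, and
Section~\ref{s:riemann} proves Theorems~\ref{t2} and~\ref{t4} and
Corollary~\ref{c5}.

\section{Spectral data along the flow}\label{s:data}

\subsection{Transfer matrices and Weyl functions}
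Put $Q=\left(\begin{smallmatrix}0&q\\ \bar q&0\end{smallmatrix}\right)$,
$\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and
\[
 \sU=-iz\sigma_3+i\sigma_3Q,\qquad
 \sV=z\sU-\tfrac12Q_x-\tfrac i2|q|^2\sigma_3.
\]
We use two facts from \cite[Theorems 1, 2, 49 and Proposition 37]{KWXZ}. First,
$q,q_x,q_{xx},q_t$ are continuous, and are bounded on each strip $|t|\le t_0$.
Second, the equations $f_x=\sU f$ and $f_t=\sV f$ are compatible, and square
integrability of a simultaneous solution at $-\infty$, or at $+\infty$, does not
depend on $t$.

Points of space-time are written $P=(x,t)$, and $O=(0,0)$. Define $T(P,P';z)$ by
$f(P)=T(P,P';z)f(P')$. It is entire in $z$ and has determinant one. The
symmetries of $\sU$ and $\sV$ give
\begin{equation}\label{sym}
 T(\bar z)=\sigma_1\overline{T(z)}\sigma_1,\qquad
 T(\bar z)^*=\sigma_1T(z)^\tp\sigma_1.
\end{equation}
Hence $\log\|T\|$ is nonnegative, subharmonic on $\C$ and even in $y$. Also
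$\|T^{-1}\|=\|T\|$. The form $J(f)=|f_1|^2-|f_2|^2$ satisfies
$\partial_xJ=2y|f|^2$, and it is preserved by $T$ when $z$ is real.

Let $m_\pm(P;z)$ be the Weyl functions of $q(t,x+\cdot)$. The vectors
\[
 \psi_-(P)=T(P,O)(1,m_-)^\tp,\qquad \psi_+(P)=T(P,O)(m_+,1)^\tp
\]
are nonzero multiples of $(1,m_-(P))^\tp$ and $(m_+(P),1)^\tp$. We need the
following standard properties of the Weyl functions of a potential $v$; see
\cite{CG} for the general theory.
\begin{enumerate}[label=\textup{(W\arabic*)},leftmargin=*]
\item\label{w1} As a function of the base point, $m_-$ solves
$m'=2izm-i\bar v-ivm^2$. If $|v|\le M$, integration from $-\infty$ gives
$|m_-|\le M/y$. The Schwarz--Pick lemma then gives
$1-|m_-|\ge c_M\min(y,1)$. The same bounds hold for $m_+$. If
$v\in W^{1,\infty}$, then, as $y\to\infty$,
\[
 m_-(iy)=\frac{\overline{v(0)}}{2iy}+O(y^{-2}),\qquad
 m_+(iy)=\frac{v(0)}{2iy}+O(y^{-2}).
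\]
\item\label{w2} If $v_n\to v$ weakly in $L^2_\loc$, the Weyl functions converge
locally uniformly on $\C_+$. Indeed, the spatial transfer matrices converge, and
the Weyl disks of $v$ shrink to points.
\item\label{w3} If $E_0\notin\sigma_-$, then $m_-$ continues analytically to a
neighborhood of $E_0$, with modulus one on the real axis. The same holds for
$m_+$ and $\sigma_+$.
\end{enumerate}

\subsection{The spectral matrix}
For $|a|,|b|\le1$ with $ab\ne1$, set $\psi=(1,a)^\tp$, $\phi=(b,1)^\tp$,
$K=\left(\begin{smallmatrix}0&b\\a&0\end{smallmatrix}\right)$, and
\begin{equation}\label{defM}
 \cM(a,b)=\frac{\psi\phi^\tp+\phi\psi^\tp}{\det(\psi,\phi)}\,\sigma_1
 =\frac1{1-ab}\begin{pmatrix}1+ab&2b\\2a&1+ab\end{pmatrix}
 =(I+K)(I-K)^{-1}.
\end{equation}
For a matrix $B$, write $\Re B=(B+B^*)/2$. Since
$\Re\cM=(I-K^*)^{-1}(I-K^*K)(I-K)^{-1}$, we have $\Re\cM\ge0$ and
\begin{equation}\label{det}
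 \det\Re\cM(a,b)=\frac{(1-|a|^2)(1-|b|^2)}{|1-ab|^2}
 =1-\left|\frac{a-\bar b}{1-ab}\right|^2.
\end{equation}
Subtracting entries in \eqref{defM} gives
\begin{equation}\label{diff}
 \cM(a,b)-\cM(a,c)=\frac{2(b-c)}{(1-ab)(1-ac)}\,\psi\psi^\tp\sigma_1.
\end{equation}

An analytic matrix function $\cM(z)$ on $\C_+$ with $\Re\cM\ge0$ has a
nonnegative boundary measure $d\rho=\lim_{y\downarrow0}\Re\cM(E+iy)\,dE$. Its
absolutely continuous part has density $\Re\cM(E+i0)$. Locally uniform
convergence of such functions implies vague convergence of their measures. When
$\cM$ is formed from the two Weyl functions of $v$, the measure $\rho$ is the
spectral matrix of $D_v$, and $\supp\rho=\sigma(D_v)$.

\begin{lemma}\label{l:contour}
Let $\cM$ and $\rho$ be as above. Let $I=[E_1,E_2]$, and let $\Gamma$ be the
polygonal path through $E_1$, $E_1+ih$, $E_2+ih$, $E_2$. Suppose that the matrix
function $A$ is analytic near the rectangle $I\times[-h,h]$. Then
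$A(z)\cM(z)A(\bar z)^*$ has boundary measure $A\,d\rho\,A^*$ near $I$. If $\chi$
is entire, is real on $\R$, and has double zeros at $E_1$ and $E_2$, then
\[
 \int_I\chi A\,d\rho\,A^*=\Re\int_\Gamma\chi(z)A(z)\cM(z)A(\bar z)^*\,dz.
\]
\end{lemma}

\begin{proof}
The function $y\cM(E+iy)$ is locally bounded up to the real axis, and tends to
zero for almost every $E$ as $y\downarrow0$. So the analytic factors may be
replaced by their values at $E$ when the boundary limit is taken. This proves
the first assertion. For the second, apply Cauchy's theorem to
$I\times[\eta,h]$ and let $\eta\downarrow0$.
\end{proof}

Put $\cM_P=\cM(m_-(P),m_+(P))$, with measure $\rho_P$. The first expression in
\eqref{defM} is unchanged when $\psi$ or $\phi$ is multiplied by a scalar. With
$T=T(P,O)$, it follows from \eqref{sym} that
\begin{equation}\label{transport}
 \cM_P(z)=T(z)\cM_O(z)T(\bar z)^*,\qquad d\rho_P=T\,d\rho_O\,T^*.
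\end{equation}
By \eqref{det}, the function $R$ is the same at every point $P$.

\subsection{Growth of the Weyl solutions}
For $z\in\C_+$, define
\[
 w(P;z)=\log|\psi_{-,1}(P;z)|,\qquad \theta(P;z)=y(x+2Et),\qquad
 \ell(P;z)=\log\frac2{1-|m_-(P;z)|}.
\]
The function $w(P;\cdot)$ is harmonic, and equals $\theta(P;\cdot)$ when $q=0$.

\begin{lemma}\label{l:norm}
For all $P,P'$ and $z\in\C_+$,
\begin{gather}
 -1\le\log\|T(P,P')\|-|w(P)-w(P')|\le\ell(P)+\ell(P')+1,\label{normw}\\
 \bigl|\log|\psi_+(P)|+w(P)\bigr|\le\ell(P)+\ell(O)+1.\label{plus}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\psi_{-,1}|\le|\psi_-|\le\sqrt2|\psi_{-,1}|$, and likewise for
$\psi_+$ and $\psi_{+,2}$. Together with $\|T^{-1}\|=\|T\|$, this gives the lower
bound in \eqref{normw}. The Wronskian
\[
 W=\det(\psi_-,\psi_+)=\psi_{-,1}(P)\psi_{+,2}(P)\bigl(1-m_-(P)m_+(P)\bigr)
\]
is independent of $P$, and its last factor has modulus between $2e^{-\ell(P)}$
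and $2$. This gives \eqref{plus}. Finally,
$T(P,P')=\Psi(P)\Psi(P')^{-1}$ with $\Psi=(\psi_-,\psi_+)$, so
\[
 \|T(P,P')\|\le\frac{|\psi_-(P)||\psi_+(P')|+|\psi_+(P)||\psi_-(P')|}{|W|}
 \le e^{w(P)-w(P')+\ell(P')}+e^{w(P')-w(P)+\ell(P)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:initial}
There is $C$, depending only on $\|q_0\|_{W^{1,\infty}}$, such that for
$s,s'\in\R$,
\begin{align}
 \log\|T((s,0),(s',0);z)\|&\le|s-s'|\bigl(|y|+C\br z^{-1}\bigr)+C
 &&(z\in\C),\label{T0}\\
 |w((s,0);z)-sy|&\le C|s|\br z^{-1}+C+\log^+(1/y)&&(z\in\C_+).\label{w0}
\end{align}
For each fixed $P$, the function $\log\|T(P,O)\|$ is bounded on $\R$, and
$w(P)-\theta(P)$ is bounded on $\C_+$.
\end{lemma}

\begin{proof}
The matrix $G=I+Q/(2z)$ satisfies
$\sU G=G(-iz\sigma_3)+\frac i{2z}|q|^2\sigma_3$. Hence, for large $|z|$,
\[
 G^{-1}(\sU G-G_x)=-iz\sigma_3+O(|z|^{-1}),\qquad
 G^{-1}(\sV G-G_t)=-iz^2\sigma_3+O(1),
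\]
uniformly on each time strip. For bounded $z$, the matrices $\sU$ and $\sV$ are
themselves bounded there. Gronwall's inequality gives \eqref{T0} and
\begin{equation}\label{rough}
 \log\|T(P,O;z)\|\le|y|(|x|+2|tE|)+C_P.
\end{equation}

Let $s\ge0$. The upper bound for $w$ in \eqref{w0} follows from \eqref{T0}.
Since $\partial_xJ\ge2yJ$, property \ref{w1} gives
\[
 e^{2w((s,0))}\ge J(\psi_-(s,0))\ge e^{2sy}(1-|m_-|^2)\ge c\,e^{2sy}\min(y,1),
\]
which is the lower bound. For $s<0$, apply these estimates with base point $s$.

By \eqref{normw} and \eqref{rough}, $w(P)$ is $O(\br z^2)$ and has bounded
boundary values. Subtract their Poisson integral. By reflection and Liouville's
theorem, what remains is a linear combination of $y$ and $Ey$. In the sector
$y\ge1+|E|$ we have $m_-=O(1/|z|)$ along any fixed path from $O$ to $P$.
Integrating
\[
 \partial_x\log\psi_{-,1}=-iz+iqm_-,\qquad
 \partial_t\log\psi_{-,1}=-iz^2-\tfrac i2|q|^2+(izq-\tfrac12q_x)m_-
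\]
along the path gives $w(P)=\theta(P)+O(1)$ in the sector. So the linear
combination is $\theta(P)$.
\end{proof}

\section{The limiting phase}\label{s:phase}

\subsection{Nodal domains}
Functions on $\C_+$ will be extended to the lower half-plane by
$u(\bar z)=u(z)$.

\begin{definition}
A \emph{phase} is a real harmonic function $u$ on $\C_+$, bounded on bounded
sets, such that $|u|$ agrees almost everywhere with a subharmonic function on
$\C$.
\end{definition}

\begin{lemma}\label{l:compact}
Let $h_n$ be harmonic on $\C_+$. Let $f_n\ge0$ be subharmonic on $\C$ and even
in $y$. Suppose that on each bounded subset of $\C_+$ there are $C$ and
$\varepsilon_n\to0$ with
\[
 |h_n|\le C+\varepsilon_n\log^+(1/y),\qquad
 \bigl|f_n-|h_n|\bigr|\le\varepsilon_n\bigl(1+\log^+(1/y)\bigr).
\]
Then the $f_n$ are locally uniformly bounded on $\C$. Along a subsequence, $h_n$
converges locally uniformly on $\C_+$ to a phase $u$, and $f_n\to|u|$ in
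$L^1_\loc(\C)$.
\end{lemma}

\begin{proof}
The $h_n$ form a normal family. Since $\log^+(1/|y|)$ is locally integrable,
dominated convergence gives $f_n\to|u|$ in $L^1_\loc$, and so $\Delta|u|\ge0$.
The uniform bound follows from the sub-mean value inequality.
\end{proof}

The next lemma is a variant of Kato's inequality. Its point is that a phase
need not be continuous up to the real axis.

\begin{lemma}\label{l:nodal}
Let $u$ be a phase, and let $\Omega$ be a union of components of
$\{z\in\C_+:u(z)\ne0\}$. If $u$ is bounded on $\Omega$, and the area of
$\Omega\cap\{|z|<r\}$ is $o(r^2)$ as $r\to\infty$, then $\Omega$ is empty.
\end{lemma}

\begin{proof}
Let $f$ be the subharmonic representative of $|u|$. It is locally bounded, so
$f\in H^1_\loc(\C)$. Let $g$ equal $f$ on $\Omega$ and on its mirror image, and
zero elsewhere. Off the real axis, $g$ is locally Lipschitz, with
$\nabla g=1_{\{g>0\}}\nabla f$ almost everywhere. Since $g$ is even in $y$, it
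belongs to $H^1_\loc(\C)$.

Take $0\le\zeta\in C_c^\infty(\C)$ and test $\Delta f\ge0$ against
$\zeta\min(g/\delta,1)$. This gives
\[
 0\ge\int\min(g/\delta,1)\,\nabla f\cdot\nabla\zeta
 +\frac1\delta\int_{\{0<g<\delta\}}\zeta|\nabla f|^2
 \ge\int\min(g/\delta,1)\,\nabla g\cdot\nabla\zeta.
\]
Letting $\delta\downarrow0$, we obtain $\Delta g\ge0$. The averages of $g$ over
large disks tend to zero. Thus $g=0$ by the sub-mean value inequality.
\end{proof}

\subsection{A linear bound}
The constants in the last part of Lemma~\ref{l:initial} depend on the size of
the solution at intermediate times. The following estimate removes this
dependence.

\begin{proposition}\label{p:linear}
Suppose that $|P_n|\to\infty$ and $\sup_n|m_-(P_n;i)|<1$. Then there is $K$ such
that
\[
 |w(P_n;z)-\theta(P_n;z)|\le K\bigl(|P_n|+\log|z+3i|\bigr)
 \qquad(z\in\C_+).
\]
\end{proposition}

\begin{proof}
By the Schwarz--Pick lemma and \ref{w1},
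\begin{equation}\label{ell}
 \ell(P;z)\le C+2\log\br z+\log^+(1/y)
\end{equation}
whenever $P$ is one of the $P_n$ or lies on the line $t=0$. Put
\[
 \beta_n=w(P_n)-\theta(P_n),\qquad
 \varpi_n(z)=|P_n|+\log|z+3i|,\qquad
 K_n=\sup_{E\in\R}\frac{1+\log\|T(P_n,O;E)\|}{\varpi_n(E)}.
\]
By Lemma~\ref{l:initial}, $K_n$ is finite and $\beta_n$ is bounded. The boundary
values of $|\beta_n|$ are at most $K_n\varpi_n$ by \eqref{normw}, and $\varpi_n$
is positive and harmonic. Hence $|\beta_n|\le K_n\varpi_n$ on $\C_+$. It remains
to show that $K_n$ is bounded.

Suppose that $K_n\to\infty$ along a subsequence. Choose $E_n\in\R$ so that
\begin{equation}\label{large}
 1+\log\|T(P_n,O;E_n)\|\ge\tfrac12L_n,\qquad L_n=K_n\varpi_n(E_n).
\end{equation}
Then $|P_n|+\log\br{E_n}=o(L_n)$. We have
$\varpi_n(E_n+\zeta)\le\varpi_n(E_n)+\log(1+|\zeta|)$ and
$\varpi_n(E_n)\to\infty$. So the functions $\beta_n(E_n+\zeta)/L_n$ are
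uniformly bounded on bounded subsets of $\C_+$, and a subsequence converges to a
harmonic function $\beta$ with $|\beta|\le1$.

We compare $P_n=(x_n,t_n)$ with points of the initial line. Fix $s\in\R$, and put
\[
 s_n=x_n+2E_nt_n,\qquad P_n^s=(s_n+sL_n,0),
\]
\[
 h_n(\zeta)=\frac{w(P_n;E_n+\zeta)-w(P_n^s;E_n+\zeta)}{L_n},\qquad
 f_n(\zeta)=\frac{\log\|T(P_n,P_n^s;E_n+\zeta)\|}{L_n}.
\]
Observe that
\[
 \theta(P_n;E_n+\zeta)=(s_n+2t_n\Re\zeta)\Im\zeta,\qquad
 \frac{|s_n|}{\br{E_n+\zeta}}\le C|P_n|\br\zeta.
\]
Therefore \eqref{w0} gives, on bounded sets,
\[
 \bigl|h_n(\zeta)-\beta_n(E_n+\zeta)/L_n+s\Im\zeta\bigr|
 \le C|s|+o(1)\bigl(1+\log^+(1/\Im\zeta)\bigr),
\]
where $C$ is the constant in \eqref{w0}. By \eqref{normw} and \eqref{ell},
Lemma~\ref{l:compact} applies. It produces a phase $u_s$ with
\[
 |u_s-\beta+s\Im\zeta|\le C|s|\qquad\text{on }\C_+.
\]

If $s>0$, the set $\{u_s>0\}$ lies in a horizontal strip, and $u_s$ is bounded
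on it. By Lemma~\ref{l:nodal} the set is empty. Thus
$\beta\le s\Im\zeta+Cs$ for every $s>0$, and so $\beta\le0$. Negative values of
$s$ give $\beta\ge0$ in the same way.

Now take $s=0$. Since $u_0=\beta=0$, we have $f_n\to0$ in $L^1_\loc$, and hence
$f_n(0)\to0$. By \eqref{T0},
\[
 \log\|T(P_n,O;E_n)\|\le L_nf_n(0)+C|s_n|\br{E_n}^{-1}+C=o(L_n).
\]
This contradicts \eqref{large}.
\end{proof}

\subsection{The transition energy}

\begin{proposition}\label{p:sign}
Let $\hat P=(\hat x,\hat t)$ be a unit vector with $\hat t\ge0$. Let $u$ be a
phase such that $u-\theta(\hat P)$ is bounded. Then there is
$e\in[-\infty,\infty]$ with the following property: each real $E_0\ne e$ has a
neighborhood in $\C_+$ on which $u$ is nonzero and has the sign of $E_0-e$. If
$\hat t>0$, then $e$ is finite. If $\hat P=(\pm1,0)$, then $e=\mp\infty$.
\end{proposition}

\begin{proof}
Write $\theta=\theta(\hat P)$, and let $|u-\theta|\le C_0$. If
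$\hat P=(\pm1,0)$, the set $\{\pm u<0\}$ lies in a strip on which $u$ is
bounded. It is empty by Lemma~\ref{l:nodal}, so $\pm u>0$ on $\C_+$.

Let $\hat t>0$. Each of the two sets $\{z\in\C_+:\pm\theta>C_0\}$ is connected,
so it lies in one component of $\{u\ne0\}$. Any further component would lie in
$\{|\theta|\le C_0\}$, which Lemma~\ref{l:nodal} excludes. Hence $\{u>0\}$ and
$\{u<0\}$ are both connected.

Let $\mathcal N$ be the zero set of $u$ in $\C_+$. It contains no critical point
of $u$. At such a point there would be at least four sectors of alternating
sign. Joining two positive sectors within $\{u>0\}$ would give a Jordan curve on
which $u\ge0$ and which encloses a negative sector, contrary to the minimum
principle. Likewise $\mathcal N$ contains no closed curve. So $\mathcal N$ is a
disjoint union of properly embedded curves, each of which separates $\C_+$.
Since there are only two nodal domains, $\mathcal N$ is a single curve.

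Each end of $\mathcal N$ converges to a point of $\R\cup\{\infty\}$. To see
this, map $\C_+$ to the unit disk. If the argument along an end did not
converge, that end would cross every radius in some sector arbitrarily close to
the circle. Zeros of $u$ would then accumulate nontangentially at every point of
a real interval. By Fatou's theorem the boundary values of $u$ would vanish
almost everywhere on the interval, so $u$ would extend harmonically across it by
odd reflection. The real analytic function $u/y$ would vanish on the interval as
well. Thus $u$ would have zero Cauchy data, which is impossible.

The curve $\mathcal N$ is unbounded, because $u$ changes sign on every large
semicircle. Therefore it accumulates at no more than one real point. Near every
other real point, $u$ has a fixed sign in $\C_+$.

Suppose this sign were negative at all points of a half-line $(E_1,\infty)$.
Near those points $u=-|u|$, so the even extension of $u$ would be superharmonic
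on $\{E>E_1\}$. Consider the disk of radius $r$ centered at $E_1+r$. The value
at its center is at most $C_0$, whereas the average over it is at least
$c\hat tr^2$ for large $r$. This is a contradiction. Similarly, the sign cannot
be positive on a half-line $(-\infty,E_1)$. Hence $\mathcal N$ has a real
endpoint $e$, and the sign is negative to its left and positive to its right.
\end{proof}

\section{Reflectionless limits}\label{s:refl}

In this section the hypotheses of Theorem~\ref{t1} are in force. Put
$P_n=(x_n,t_n)$, $L_n=|P_n|$ and $T_n=T(P_n,O)$. Then $P_n/L_n$ converges to the
unit vector $\hat P$ determined by $\xi$. Let $m_\pm^*$ and $\rho_*$ be the Weyl
functions and the spectral matrix of $q_*$. By \ref{w2},
$m_\pm(P_n)\to m_\pm^*$, and so $\rho_{P_n}\to\rho_*$ vaguely.

Since $|m_-^*(i)|<1$, Proposition~\ref{p:linear} and the bound \eqref{ell} are
available. Apply Lemma~\ref{l:compact} to $w(P_n)/L_n$ and $\log\|T_n\|/L_n$,
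and use \eqref{plus}. After passing to a subsequence, we obtain a phase $u$ such
that $u-\theta(\hat P)$ is bounded and
\begin{align}
 L_n^{-1}\log|\psi_\mp(P_n;z)|&\longrightarrow\pm u(z)
 &&\text{locally uniformly on }\C_+,\label{conv}\\
 \log\|T_n(z)\|&\le CL_n&&\text{on each bounded subset of }\C.\label{crude}
\end{align}
Let $e$ be given by Proposition~\ref{p:sign}.

\subsection{Removing one half-line}
For a constant $c$ with $|c|\le1$, let $\rho^c$ be the boundary measure of
$\cM(m_-(z),c)$.

\begin{proposition}\label{p:key}
Let $I=[E_1,E_2]\subset(-\infty,e)$, and let $\chi\ge0$ be continuous with
support in the interior of $I$. There are continuous functions $\chi_n\ge0$,
converging to $\chi$ uniformly on $I$, such that for every $|c|\le1$,
\[
 \lim_{n\to\infty}\int_I\chi_nT_n\,d\rho^c\,T_n^*=\int\chi\,d\rho_*.
\]
The same holds for $I\subset(e,\infty)$, with $\cM(c,m_+(z))$ in place of
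$\cM(m_-(z),c)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:sign} and compactness, $u<0$ on a rectangle whose base is
a real interval slightly larger than $I$. Hopf's lemma gives $\delta>0$ and
$h_0\in(0,1)$ such that
\begin{equation}\label{hopf}
 u(E+iy)\le-\delta y\qquad(E\in I,\ 0<y\le h_0).
\end{equation}
Put
\[
 F_n(z)=T_n(z)\bigl(\cM(m_-,m_+)-\cM(m_-,c)\bigr)T_n(\bar z)^*.
\]
By \eqref{diff} and \eqref{sym}, $F_n$ is a scalar multiple of
$\psi_-(P_n)\psi_-(P_n)^\tp\sigma_1$. By \ref{w1},
\begin{equation}\label{Fn}
 \|F_n(z)\|\le Cy^{-2}|\psi_-(P_n;z)|^2\qquad(0<y\le1).
\end{equation}
Using \eqref{crude}, choose $C_1$ so that $|\psi_-(P_n;z)|\le e^{C_1L_n}$ on
$I\times(0,1]$.

Let $d>0$ be the distance from $\supp\chi$ to $\{E_1,E_2\}$. Fix, in this order,
\[
 \gamma=4C_1/d^2,\qquad 0<h<\min(h_0,\ d/2,\ \delta/\gamma).
\]
With $\pi_0(z)=(z-E_1)^2(z-E_2)^2$, define the entire functions
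\[
 \chi_n(z)=\pi_0(z)\sqrt{\frac{\gamma L_n}\pi}
 \int_\R e^{-\gamma L_n(z-s)^2}\frac{\chi(s)}{\pi_0(s)}\,ds.
\]
They are nonnegative on $\R$ and converge to $\chi$ uniformly on $I$. By
Lemma~\ref{l:contour} and \eqref{transport},
\begin{equation}\label{deform}
 \int_I\chi_n\,d\rho_{P_n}-\int_I\chi_nT_n\,d\rho^c\,T_n^*
 =\Re\int_\Gamma\chi_n(z)F_n(z)\,dz.
\end{equation}

On the vertical sides of $\Gamma$,
\[
 |\chi_n|\le Cy^2\sqrt{L_n}\,e^{\gamma L_n(h^2-d^2)}
 \le Cy^2\sqrt{L_n}\,e^{-3C_1L_n}.
\]
By \eqref{Fn}, the integrand there is $O(\sqrt{L_n}\,e^{-C_1L_n})$. On the
horizontal side, $|\chi_n|\le Ce^{\gamma h^2L_n}$. There \eqref{conv} and
\eqref{hopf} give $|\psi_-(P_n)|^2\le e^{-\delta hL_n}$ for large $n$. Since
$\gamma h<\delta$, this part is exponentially small as well.

Thus \eqref{deform} tends to zero. Its first term tends to $\int\chi\,d\rho_*$,
which proves the assertion. For $I\subset(e,\infty)$, the corresponding
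difference is a multiple of $\psi_+(P_n)\psi_+(P_n)^\tp\sigma_1$, and the same
proof applies with $-u$ in place of $u$.
\end{proof}

\subsection{Proof of Theorem~\ref{t1}}\label{s:proof}
We treat $(-\infty,e)$. The other half-line is handled in the same way.

Let $|c|<1$, and put $\tau_c(E)=\det\Re\cM(m_-(E),c)$. Since $\det T_n=1$, the
absolutely continuous part of $T_n\,d\rho^c\,T_n^*$ has a density with
determinant $\tau_c$. The function $\sqrt{\det}$ is superadditive and
homogeneous on nonnegative $2\times2$ matrices. Hence
\[
 \Bigl(\det\int_I\chi_nT_n\,d\rho^c\,T_n^*\Bigr)^{1/2}
 \ge\int_I\chi_n\sqrt{\tau_c}\,dE.
\]
By Proposition~\ref{p:key},
$(\det\int\chi\,d\rho_*)^{1/2}\ge\int\chi\sqrt{\tau_c}\,dE$. Let $\chi$ run
through tent functions shrinking to a point. Lebesgue's differentiation theorem
gives
\[
 \det\Re\cM\bigl(m_-^*(E),m_+^*(E)\bigr)\ge\tau_c(E)
 \qquad\text{for almost every }E<e.
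\]
Now let $c$ range over a countable dense subset of the disk. If $E\in\Sigma_-$,
then $\tau_c(E)\to1$ as $c\to\overline{m_-(E)}$, by \eqref{det}. So the left side
equals one almost everywhere on $\Sigma_-\cap(-\infty,e)$. By \eqref{det} again,
$m_-^*=\overline{m_+^*}$ there. This proves (i).

Next let $E_0<e$ with $E_0\notin\sigma_-$. Using \ref{w3}, choose $c$ with
$|c|=1$ and $c\,m_-(E_0)\ne1$. Then $\cM(m_-,c)$ is analytic near $E_0$. Its real
part vanishes on the real axis there, because the matrix $K$ in \eqref{defM} is
unitary. Thus $\rho^c$ vanishes near $E_0$, and so does $\rho_*$, by
Proposition~\ref{p:key}. Finally, \eqref{transport} shows that
$\supp\rho_*\subset\supp\rho_O=\sigma(D_{q_0})$. This proves (ii). The last
assertion is part of Proposition~\ref{p:sign}.\qed

\section{The Riemann problem and soliton resolution}\label{s:riemann}

\subsection{A uniform bound}
We use a trace formula of the type introduced by Gesztesy and Simon \cite{GS};
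see \cite{CG} for Dirac operators.

\begin{proof}[Proof of Theorem~\ref{t2}]
Fix $P$ and $|\omega|=1$. With $a=m_-(P;z)$ and $b=m_+(P;z)$, put
\[
 F(P;z)=\frac{(1+\omega a)(1+\bar\omega b)}{1-ab},\qquad
 \zeta_1=\frac{1-\omega a}{1+\omega a},\qquad
 \zeta_2=\frac{1-\omega\bar b}{1+\omega\bar b}.
\]
Then $2/F=\zeta_1+\bar\zeta_2$ has positive real part, and
\[
 |\sin\arg F|=\frac{|\Im(\zeta_1-\zeta_2)|}{|\zeta_1+\bar\zeta_2|}
 \le\frac{|\zeta_1-\zeta_2|}{|\zeta_1+\bar\zeta_2|}
 =\left|\frac{a-\bar b}{1-ab}\right|.
\]
So $\arg F$ is a bounded harmonic function. Since $R$ does not depend on $P$,
its boundary values satisfy $|\arg F(P;E)|\le\frac\pi2R(E)$. By \ref{w1},
$y\arg F(P;iy)\to-\Re(\omega\overline{q(P)})$ as $y\to\infty$. The Poisson
formula therefore gives
\begin{equation}\label{trace}
 \Re\bigl(\omega\overline{q(P)}\bigr)=-\frac1\pi\int_\R\arg F(P;E)\,dE.
\end{equation}
As $\omega$ is arbitrary, $|q(P)|\le\frac12\int R$.

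Any sequence $q(t_n,x_n+\cdot)$ thus has a subsequence that converges weak-$*$
to some $q_*\in L^\infty$. Let $s_n\to s$. By \ref{w2}, the Weyl functions at
$(x_n+s_n,t_n)$ converge to those of $q_*(s+\cdot)$. The boundary values of
$\arg F$ then converge weak-$*$, and they are dominated by $\frac\pi2R\in L^1$.
By \eqref{trace}, $q(t_n,x_n+s_n)$ converges to a limit that depends only on
$s$. This is equivalent to locally uniform convergence of $q(t_n,x_n+\cdot)$.
\end{proof}

\subsection{Perturbed backgrounds}
For $v\in W^{2,\infty}$ and large $|z|$, put
\[
 \mu=\frac{\bar v}{2z}-\frac{i\bar v_x}{4z^2},\qquad
 \mu^\#=\frac v{2z}+\frac{iv_x}{4z^2},\qquad
 G_v=(1-\mu\mu^\#)^{-1/2}\begin{pmatrix}1&\mu^\#\\ \mu&1\end{pmatrix}.
\]
The matrix $G_v$ has determinant one and the symmetry \eqref{sym}. The function
$\mu$ solves the Riccati equation in \ref{w1} up to an error $O(z^{-2})$.
Consequently,
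\[
 G_v^{-1}(\sU G_v-\partial_xG_v)
 =\begin{pmatrix}-i\lambda_v&r_v^\#\\ r_v&i\lambda_v\end{pmatrix},
 \qquad \lambda_v=z+O(z^{-1}),\qquad r_v,\,r_v^\#=O(z^{-2}),
\]
where $\lambda_v$ is real and $r_v^\#=\bar r_v$ for real $z$. The quantities
$z(\lambda_v-z)$ and $z^2r_v$ are analytic in $z$ near infinity, and are
uniformly Lipschitz functions of $(v,v_x,v_{xx})$ on bounded sets. In these
coordinates, the Weyl functions of $v$ at the base point $x$ become
\[
 n_-=\frac{m_--\mu}{1-\mu^\#m_-},\qquad n_+=\frac{m_+-\mu^\#}{1-\mu m_+}.
\]
They are bounded, and $n_-'=2i\lambda_vn_-+r_v-r_v^\#n_-^2$. For large $|E|$ and
$0<y\le1$, Cauchy's estimates give $\Im\lambda_v\ge y/2$. Integrating from
$-\infty$, and arguing similarly for $n_+$, we obtain
\begin{equation}\label{nsmall}
 |n_\pm|\le CE^{-2}y^{-1}.
\end{equation}

\begin{proposition}\label{p:background}
Let $p$ be a background with spectrum $\sE$, and let $q_0-p\in W^{2,1}(\R_-)$.
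Then $\sigma_-\subset\sE$, and $\Sigma_-\supset\sE$ up to a null set. Moreover,
the boundary value $n_-(E)$ for $q_0$ at $x=0$ is integrable near $E=\pm\infty$.
\end{proposition}

\begin{proof}
The first inclusion follows from Weyl's theorem, since $q_0-p\to0$ at $-\infty$.
Write $m_p(x;E)$ and $n_p(x;E)$ for the functions $m_-$ and $n_-$ of $p$. Put
\[
 \sE_k=\sE\cap[k,k+1],\qquad g_k=|[k-1,k+2]\setminus\sE|.
\]

\smallskip\noindent\textit{Estimates for the background.}
On $\sE$ the spectral density of $p$ at $x$ has trace
$2(1+|m_p|^2)/(1-|m_p|^2)$. By \ref{w1}, the spectral matrix of a unit interval
is bounded uniformly in $x$ and in the interval. Hence
\begin{equation}\label{mass}
 \int_{\sE_k}\frac{dE}{1-|m_p(x;E)|^2}\le C.
\end{equation}
For large $|k|$ the same holds with $n_p$, because
$1-|n_p|^2\asymp1-|m_p|^2$ on the real axis.

Apply Lemma~\ref{l:contour} to the spectral matrix of $p$ at $x$, with
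$A=G_p^{-1}$, $I=[k-1,k+2]$, $h=1$ and $\chi=(z-k+1)^2(z-k-2)^2$. Half the trace
of $A(z)\cM(z)A(\bar z)^*$ equals $(1+n_-n_+)/(1-n_-n_+)$. By \eqref{nsmall},
this is $1+O(k^{-4}y^{-2})$ when $y\ge C_2k^{-2}$, for a suitable $C_2$. By
\ref{w1}, it is $O(1/y)$ for smaller $y$. So the contour integral is
$\int_I\chi\,dE+O(k^{-4})$.

The boundary measure of this function is nonnegative, and on $\sE$ it has
density $1+2|n_p|^2/(1-|n_p|^2)$. It follows that
\[
 \int_{\sE_k}\frac{|n_p|^2}{1-|n_p|^2}\,dE\le C(g_k+k^{-4}).
\]
By the Cauchy--Schwarz inequality and \eqref{mass},
\begin{equation}\label{np}
 \int_{\sE_k}\frac{|n_p(x;E)|}{1-|n_p(x;E)|^2}\,dE\le C(g_k^{1/2}+k^{-2}),
\end{equation}
uniformly in $x$.

\smallskip\noindent\textit{Absolutely continuous spectrum.}
Let $\delta(x)=\sum_{j\le2}|\partial_x^j(q_0-p)(x)|$. By \eqref{mass} and
Fubini's theorem,
\begin{equation}\label{finite}
 \int_{-\infty}^0\frac{\delta(x)\,dx}{1-|m_p(x;E)|^2}<\infty
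 \qquad\text{for almost every }E\in\sE.
\end{equation}
Let $m^l$ be the left Weyl function of the potential that equals $p$ on
$(-\infty,-l)$ and $q_0$ on $[-l,0]$.

For real $E$, the Riccati flows are isometries of the hyperbolic metric $d$ on
the disk. The distance between solutions of two such flows therefore grows no
faster than the hyperbolic length of the difference of the two vector fields,
evaluated along either solution. For $l'>l$ this gives
\[
 d\bigl(m^l(0;E),m^{l'}(0;E)\bigr)
 \le C\int_{-l'}^{-l}\frac{\delta(x)\,dx}{1-|m_p(x;E)|^2}.
\]
So $m^l(0;E)$ converges to a point of the open disk for almost every $E\in\sE$.
By \ref{w2}, these boundary values also converge weak-$*$ to $m_-(E)$. Hence
$|m_-(E)|<1$ almost everywhere on $\sE$.

\smallskip\noindent\textit{High energies.}
Let $n^l(x)$ be $m^l(x)$ expressed in the coordinates given by $G_{q_0}$, and
compare it with $n_p(x)$ on $[-l,0]$. At $x=-l$ their distance is at most
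$C\delta(-l)/(1-|m_p(-l)|^2)$. By \eqref{finite}, this tends to zero along some
sequence $l\to\infty$. We also have
\[
 |\lambda_{q_0}-\lambda_p|\le C\delta/|E|,\qquad
 |r_{q_0}-r_p|\le C\delta/E^2.
\]
The comparison of flows used above now gives, for almost every large $E\in\sE$,
\[
 |n_-(E)-n_p(0;E)|\le C\int_{-\infty}^0\delta(x)\,
 \frac{|E|^{-1}|n_p(x;E)|+E^{-2}}{1-|n_p(x;E)|^2}\,dx.
\]
Integrate over $\sE_k$, and use \eqref{mass} and \eqref{np}. Off $\sE$, use
$|n_-|\le1$. The result is
\[
 \int_k^{k+1}|n_-(E)|\,dE\le C(g_k^{1/2}+k^{-2}),
\]
which is summable by Definition~\ref{d3}.
\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem~\ref{t4}]
The map $v(x)\mapsto\overline{v(-x)}$ exchanges $m_-$ with $m_+$, and $n_-$ with
$n_+$. So Proposition~\ref{p:background} applies on both half-lines. For large
real $E$,
\[
 R=\left|\frac{n_--\bar n_+}{1-n_-n_+}\right|\le C(|n_-|+|n_+|),
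\]
and hence $R\in L^1$.

Let $t_n\to\infty$ and $x_n/t_n\to\xi$. By Theorem~\ref{t2}, a subsequence of
$q(t_n,x_n+\cdot)$ converges locally uniformly. By Theorem~\ref{t1}, the limit
belongs to $\cR(\sE_-\vee_e\sE_+,e)$, where $e$ comes from the phase $u$ of
Section~\ref{s:refl}. We show that the even extension of $u/\hat t$ satisfies
(a)--(c), and that these properties determine $e$. This will prove the theorem.
Properties (b) and (c) are already known. For (a), consider a real point $E_0<e$.
The case $E_0>e$ is symmetric.

Suppose that $E_0\notin\sE_-$. By \ref{w3}, $\psi_-(P_n;z)$ is analytic in a disk
around $E_0$. By \eqref{sym}, it satisfies
$|\psi_-(P_n;\bar z)|=|m_-(\bar z)||\psi_-(P_n;z)|$ there. By \eqref{conv} and
\eqref{crude}, the subharmonic functions $L_n^{-1}\log|\psi_-(P_n)|$ converge to
$u$ in $L^1$ on a small disk. So $u$ is subharmonic near $E_0$. Since $-u=|u|$
is also subharmonic there, $u$ is harmonic.

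Suppose that $E_0\in\sE_-$. Conservation of $J$ on the real axis gives
\[
 w(P_n;E)\ge\tfrac12\log(1-|m_-(E)|^2)>-\infty
 \qquad\text{for almost every }E\in\sE_-.
\]
By Proposition~\ref{p:linear} and the Poisson formula, the boundary values of
$w(P_n)/L_n$ are locally uniformly bounded and converge weakly to those of $u$.
Hence $u(E+i0)\ge0$ almost everywhere on $\sE_-$. By (c), $u(E+i0)=0$ almost
everywhere on $\sE_-\cap(-\infty,e)$.

The subharmonic representative $f$ of $|u|$ is the limit of its disk averages,
so it vanishes at almost all of these points too. A subset of $\R$ with positive
upper density at $E_0$ is not thin at $E_0$, by Wiener's criterion
\cite[Section 5.4]{Ran}. Thus $f(E_0)=0$. Upper semicontinuity of $f$ shows that
$u(z)\to0$ as $z\to E_0$. This proves (a).

Finally, let $(e,u)$ and $(\tilde e,\tilde u)$ both satisfy (a)--(c), with
$e\le\tilde e$. Near a real point outside $[e,\tilde e]$, the difference
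$u-\tilde u$ is continuous, and is harmonic wherever it is nonzero. Near a point
of $(e,\tilde e)$, property (c) gives $|u-\tilde u|=|u|+|\tilde u|$, and both
terms are subharmonic by (a). So $|u-\tilde u|$ is subharmonic on
$\C\setminus\{e,\tilde e\}$. It is bounded by (b), and is therefore constant. It
vanishes on the nonempty set $\sE_-\cap(-\infty,e)$. Hence $u=\tilde u$, and (c)
gives $e=\tilde e$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c5}]
It suffices to show that $R\in L^1$, that $\sigma_\pm\subset\sE$, and that
$\Sigma_\pm\supset\sE$ up to null sets. Indeed, given any $t_n\to\infty$ and any
$x_n$, Theorems~\ref{t2} and~\ref{t1} then provide a subsequence of
$q(t_n,x_n+\cdot)$ that converges locally uniformly to an element of $\cR(\sE)$
or of some $\cR(\sE,\lambda_j)$. In case (A) these facts were proved above.

In case (B), write $q_0=\varrho e^{i\phi}$ for large $|x|$. Then $\varrho\to1$
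and $\phi'\to0$. Conjugation by $e^{i\phi\sigma_3/2}$ turns $D_{q_0}$, near each
end of the line, into a decaying perturbation of $D_1$. Thus
$\sigma_\pm\subset\sE$.

For the other two facts we follow the argument of Deift and Killip \cite{DK}.
Let $v$ be smooth, and equal to a constant of modulus one on each of two
half-lines. Let $R_v$ be the modulus of its reflection coefficient. In the trace
identity for the Hamiltonian at finite density \cite[Part~I, Chapter~III]{FT},
the eigenvalues contribute positively. The identity therefore gives, with an
absolute constant $C$,
\begin{equation}\label{sumrule}
 \int_{|E|>1}|E|\sqrt{E^2-1}\,\log\frac1{1-R_v^2}\,dE
 \le C\int_\R\bigl(|v'|^2+(|v|^2-1)^2\bigr)dx.
\end{equation}
Cut off $q_0$ at $\pm n$, interpolate over unit intervals to the constants
$q_0(\pm n)/|q_0(\pm n)|$, and mollify. This produces such functions $v_n$, with
bounded energies, converging to $q_0$ in $L^2_\loc$.

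Their spectral matrices converge vaguely. The determinant argument of
Section~\ref{s:proof} shows that every weak-$*$ limit of $(1-R_{v_n}^2)^{1/2}$
is at most $(1-R^2)^{1/2}$ almost everywhere. Since $-\log$ is convex and
decreasing, the left side of \eqref{sumrule} is finite for $R$. Hence $R<1$
almost everywhere on $\sE$, which gives $|m_\pm|<1$ there by \eqref{det}. We
also obtain $\int_{|E|>2}E^2R^2\,dE<\infty$, and so $R\in L^1$ by the
Cauchy--Schwarz inequality.
\end{proof}

\end{document}
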